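# The simple subquotients of the fundamental series of generalized Harish-Chandra modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a complex semisimple Lie algebra and $\mathfrak k$ an arbitrary algebraic subalgebra reductive in $\mathfrak g$. We classify the simple subquotients with integral central character of the fundamental series of $(\mathfrak g,\mathfrak k)$-modules, with no condition on the minimal $\mathfrak k$-type. They correspond to the indecomposable summands of explicit restrictions of Soergel bimodules, and their multiplicities in each fundamental series module are read off from a Rouquier complex. We also answer a question of Penkov and Zuckerman by listing all pairs for which their construction gives every simple $(\mathfrak g,\mathfrak k)$-module of finite type. The only non-symmetric indecomposable pair on the list with $\mathfrak k\neq0$ is $(\mathfrak{so}(7),G_2)$.

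## Introduction

The classification of simple Harish-Chandra modules and the Kazhdan–Lusztig description of composition factors are two models for the representation theory of a semisimple Lie algebra $\mathfrak g$. Penkov and Zuckerman proposed to develop such a theory for $(\mathfrak g,\mathfrak k)$-modules of finite type, where $\mathfrak k$ need not be symmetric. Their main source of modules is the fundamental series, defined by cohomological induction.

They classified the simple modules with generic minimal $\mathfrak k$-type [PZ1]. They showed that every $\mathfrak k$-type is minimal in some simple subquotient of the fundamental series [PZ2], and that fundamental series modules have finite length [PZ3]. For $\mathfrak k\simeq\mathfrak{sl}(2)$, the category of modules whose minimal $\mathfrak k$-type exceeds an explicit bound is described in [PSZ]. The survey [PZ4] names the non-generic case as the main open problem of the subject. Simple modules of finite type are holonomic [Pe], but the group of $\mathfrak k$ usually has infinitely many orbits on the flag variety, so the classical parametrization by orbits is not available.

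The purpose of this paper is to describe the fundamental series of an arbitrary pair $(\mathfrak g,\mathfrak k)$ at integral central character, without any genericity assumption. Theorem 1 classifies its simple subquotients, and Theorem 2 gives all composition multiplicities. Both answers depend only on the two Cartan subalgebras and their Weyl groups. Theorem 3, which holds for all central characters, settles the question posed at the end of [PZ2].

The use of cohomology as a fully faithful functor is due to Soergel [So1], and Lemma 2 adapts Ginzburg's proof [G]. For symmetric pairs, Proposition 1 is due to Bezrukavnikov–Vilonen [BV] and Larson–Romanov [LR]. These are the closest earlier results, and they use the finiteness of the set of orbits. Here we require only one of two complexes to be constructible along a cell decomposition, and we let the decomposition vary with that complex. The link between weight filtrations and Rouquier complexes [Ro] appears in [WW], and minimal complexes of restricted Rouquier complexes appear in [Pat]. The proof of Theorem 3 uses Vogan's minimal $\mathfrak k$-type method [V] and results of Panyushev [Pan] and Ressayre [Re].

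## 1. Conventions and Preliminaries

The ground field is $\mathbb C$. Fix Cartan subalgebras $\mathfrak t\subset\mathfrak k$ and $\mathfrak h\subset\mathfrak g$ with $\mathfrak t\subset\mathfrak h$, and a Borel subalgebra $\mathfrak b_{\mathfrak k}=\mathfrak t\oplus\mathfrak n_{\mathfrak k}$ of $\mathfrak k$. Let $W_{\mathfrak k}$ and $W$ be the Weyl groups, let $\rho$ be the half-sum of the roots of $\mathfrak n_{\mathfrak k}$, and put $s=\dim\mathfrak n_{\mathfrak k}$. Orthogonal complements and norms refer to the invariant form of [PZ2]. A superscript $\beta\in\mathfrak t^*$ denotes a weight space.

A *$\mathfrak k$-type* is a simple finite dimensional $\mathfrak k$-module $V(\mu)$, where $\mu$ is the highest weight. A *$(\mathfrak g,\mathfrak k)$-module* is a $\mathfrak g$-module which is a direct sum of $\mathfrak k$-types. It has *finite type* if all multiplicities are finite. Its *minimal* $\mathfrak k$-types are those which minimize $\|\mathrm{Re}\,\mu+2\rho\|$.

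For $\lambda\in\mathfrak t^*$, the *compatible* parabolic subalgebra $\mathfrak p_\lambda$ is the sum of the $\mathfrak g^\beta$ with $\langle\mathrm{Re}\,\lambda,\beta\rangle\ge0$. The minimal compatible parabolic subalgebras have the form $\mathfrak p=\mathfrak m\oplus\mathfrak n$, where $\mathfrak m$ is the centralizer of $\mathfrak t$. For such a $\mathfrak p$ and a simple finite dimensional $\mathfrak p$-module $E$, let $N_{\mathfrak p}(E)$ be the span of the $\mathfrak t$-weight vectors in $\mathrm{Hom}_{U(\mathfrak p)}(U(\mathfrak g),E\otimes\Lambda^{\dim\mathfrak n}\mathfrak n)$. This is a dual generalized Verma module, locally finite over the opposite parabolic subalgebra $\bar{\mathfrak p}$. The *fundamental series* consists of the modules of finite type
$$F^i(\mathfrak p,E)=R^i\Gamma(N_{\mathfrak p}(E)),$$
where $\Gamma$ is the functor of $\mathfrak k$-finite vectors on $(\mathfrak g,\mathfrak t)$-modules.

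Suppose that $V(\mu)$ is a $\mathfrak k$-type, that $\mathfrak p\subset\mathfrak p_{\mu+2\rho}$, and that $\mathfrak t$ acts on $E$ by $\mu-2\rho^\perp_{\mathfrak n}$, where $2\rho_{\mathfrak n}^\perp$ is the sum of the weights of $\mathfrak n\cap\mathfrak k^\perp$. Then $V(\mu)$ is the unique minimal $\mathfrak k$-type of $F^s(\mathfrak p,E)$ [PZ2, Theorem 2]. We call a simple module *basic* if it is a subquotient of such an $F^s(\mathfrak p,E)$ and contains $V(\mu)$. These are exactly the modules constructed in [PZ2].

**Bimodules.** Fix a Borel subalgebra $\mathfrak b\supset\mathfrak h$ of $\mathfrak g$. Put
$$R=\mathbb C[\mathfrak h],\qquad Q=\mathbb C[\mathfrak t],\qquad A=Q^{W_{\mathfrak k}}\otimes R,\qquad A_T=Q\otimes R,$$
with linear functions in degree $2$. Grading shifts are defined by $S(a)^i=S^{a+i}$. For $x\in W$ let $S_x$ be the indecomposable self-dual Soergel bimodule [So2]. In particular, $S_\sigma=R\otimes_{R^\sigma}R(1)$ for a simple reflection $\sigma$. Let $C_\sigma$ be the Rouquier complex $R(-1)\to S_\sigma$, placed in degrees $-1$ and $0$. Its differential is the nonzero bimodule map of degree zero, which is unique up to a scalar.

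Call $y\in W$ *adapted* if $y\mathfrak b$ lies in a minimal compatible parabolic subalgebra. That subalgebra is then $\mathfrak p_y=\mathfrak m+y\mathfrak b$, and every minimal compatible parabolic subalgebra arises in this way. Let $W_y\subset W$ be generated by the reflections in the simple roots $\alpha$ with $(y\alpha)|_{\mathfrak t}=0$, and let $w_y$ be its longest element. A *parameter* is a pair $(y,w)$ with $y$ adapted and $w$ of minimal length in $W_yw$.

Let $Q_y$ be $Q$, with $f\in R$ acting as multiplication by the function $t\mapsto f(y^{-1}t)$. For a parameter $(y,w)$ and a reduced expression $w=\sigma_1\cdots\sigma_r$, define
$$S_{y,w}=Q_y\otimes_RS_{w_yw}(s),\qquad C_{y,w}=S_{y,e}\otimes_RC_{\sigma_1}\otimes_R\cdots\otimes_RC_{\sigma_r}.$$
We regard these as a graded $A$-module and a complex of graded $A$-modules. Thus on the left only the action of $Q^{W_{\mathfrak k}}$ is retained.

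Finitely generated graded $A$-modules have the Krull–Schmidt property. Hence $C_{y,w}$ is the direct sum of a contractible complex and a *minimal* complex $C^{\min}_{y,w}$, in which no component of the differential between indecomposable summands is an isomorphism.

Call a nonzero graded $A$-module $S$ *centered* if the lowest and highest degrees of $S/Q_+^{W_{\mathfrak k}}S$ add up to zero. Let $\mathfrak S$ be the finite set of isomorphism classes of centered indecomposable modules, some shift of which is a summand of some $S_{y,w}$.

**Sheaves.** Let $G$ be the simply connected group of $\mathfrak g$. Let $K,T,H,B,P_y$ be the connected subgroups corresponding to $\mathfrak k,\mathfrak t,\mathfrak h,\mathfrak b,\mathfrak p_y$, and put $X=G/B$. We use equivariant derived categories with complex coefficients [BL]. The ring $A$ acts on $H_K^\bullet(X,-)$ and the ring $A_T$ acts on $H_T^\bullet(X,-)$, with $R$ acting through Chern classes of line bundles.

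For fixed $y$, the parameters $(y,w)$ label the $P_y$-orbits $P_y\,ywB/B$. Let $IC_{y,w}$ and $\nabla_{y,w}$ be the intermediate extension and the $*$-extension of the constant perverse sheaf on this orbit.

The group $B_K=K\cap P_y$ is a Borel subgroup of $K$, contained in $yBy^{-1}$. A complex $\mathcal F\in D^b_{B_K}(X)$ determines a $K$-equivariant complex $\widetilde{\mathcal F}$ on $K\times_{B_K}X$. We put
$$\mathrm{Av}\,\mathcal F=a_*\widetilde{\mathcal F}[s],$$
where $a:K\times_{B_K}X\to X$ is the action map, which is projective. The functor $\mathrm{Av}[-s]$ is right adjoint to the forgetful functor.

Fix a regular integral central character $\theta$. We need the following known facts.

**(F1)** Localization and the Riemann–Hilbert correspondence give an exact fully faithful functor $\mathcal G\mapsto M(\mathcal G)$ from perverse sheaves on $X$ to $\mathfrak g$-modules with central character $\theta$. Its image is closed under subquotients and extensions in that category, and $K$-equivariance corresponds to integrability of the $\mathfrak k$-action to $K$. The modules $M(\nabla_{y,w})$ are exactly the modules $N_{\bar{\mathfrak p}_y}(E)$ with central character $\theta$, and $L_{y,w}=M(IC_{y,w})$ is the socle of $M(\nabla_{y,w})$. See [BB], [Ka].

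**(F2)** For a $B_K$-equivariant perverse sheaf $\mathcal F$,
$$R^{s+i}\Gamma(M(\mathcal F))\simeq M({}^pH^i\mathrm{Av}\,\mathcal F).$$
Indeed, the derived Zuckerman functor localizes to the direct image along $K\times_TX\to X$ [MP], and $K/T\to K/B_K$ has affine spaces as fibers.

**(F3)** Let $IC_x$ be the intersection complex of the Schubert variety $\overline{BxB}/B$. Its stalks vanish in degrees not congruent to $\ell(x)$ modulo $2$ [KL]. The restriction of $H^\bullet(X,IC_x)$ to any stalk is surjective [G]. Finally, $H_H^\bullet(X,IC_x)\simeq S_x$ [So2], [So3].

Since $IC_{y,w}$ is the $y$-translate of $IC_{w_yw}$, (F3) gives
$$H_K^\bullet(X,\mathrm{Av}\,IC_{y,w})=H^\bullet_T(X,IC_{y,w})(s)\simeq S_{y,w}.\tag{1}$$

Put $F^i_{y,w}=R^i\Gamma(M(\nabla_{y,w}))$. By (F1), these are all the fundamental series modules with central character $\theta$.

## 2. Main Results

**Theorem 1.** *Let $\mathfrak k$ be any algebraic subalgebra reductive in $\mathfrak g$.*

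*a) There is a bijection $M\mapsto S(M)$ from the isomorphism classes of simple subquotients of the fundamental series with central character $\theta$ onto $\mathfrak S$. Every indecomposable summand of $S_{y,w}$ is a shift of some $S(M)$.*

*b) The module $R^{s+i}\Gamma(L_{y,w})$ is semisimple. The multiplicity of $M$ in it equals the multiplicity of $S(M)(-i)$ as a summand of $S_{y,w}$.*

*c) In the category of $(\mathfrak g,\mathfrak k)$-modules with central character $\theta$, the space $\mathrm{Ext}^1(M,M')$ is isomorphic to the space of $A$-module maps $S(M)\to S(M')$ of degree $1$.*

*d) Let $\theta'$ be any integral central character, and let $\Sigma$ be the set of simple reflections fixing its dominant representative. Translation from $\theta$ to $\theta'$ maps the set of those $M$ for which*
$$S(M)\otimes_RS_\sigma\not\simeq S(M)(1)\oplus S(M)(-1)\quad\text{for all }\sigma\in\Sigma$$
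*bijectively onto the simple subquotients of the fundamental series with central character $\theta'$. It annihilates the other $M$. Every fundamental series module with central character $\theta'$ is the translate of some $F^i_{y,w}$.*

**Theorem 2.** *The module $F^{s+i}_{y,w}$ has a finite filtration with semisimple layers indexed by $c\in\mathbb Z$. The multiplicity of $M$ in the layer $c$ equals the multiplicity of $S(M)(c-i)$ as a summand of the term of degree $c$ in $C^{\min}_{y,w}$.*

**Theorem 3.** *The following conditions on $(\mathfrak g,\mathfrak k)$ are equivalent.*

*a) Every simple $(\mathfrak g,\mathfrak k)$-module of finite type is basic.*

*b) Every simple finite dimensional $\mathfrak g$-module is basic.*

*c) Every nonzero weight of $\mathfrak t$ in $\mathfrak k^\perp$ is a root of $\mathfrak k$ and has multiplicity one in $\mathfrak k^\perp$.*

*d) The pair is a direct sum of pairs from the following list, where $\mathfrak s$ is simple:*
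$$(\mathfrak s,0),\quad(\mathfrak s,\mathfrak s),\quad(\mathfrak s\oplus\mathfrak s,\mathfrak s),\quad(\mathfrak{sl}(2n),\mathfrak{sp}(2n))\ (n\ge2),$$
$$(\mathfrak{so}(2n),\mathfrak{so}(2n-1))\ (n\ge4),\quad(E_6,F_4),\quad(\mathfrak{so}(7),G_2).$$

Theorems 1 and 2 rest on Proposition 1, which follows from two lemmas. Theorem 3 follows from Propositions 2 and 3.

Let $\mathcal C\subset D^b_K(X)$ be the full subcategory of summands of finite direct sums of shifts of the complexes $\mathrm{Av}\,IC_{y,w}$. By the decomposition theorem [BBD], [BL], its objects are direct sums of shifted simple perverse sheaves. Write $\mathbb H=H^\bullet_K(X,-)$.

**Proposition 1.** *For $\mathcal G,\mathcal G'\in\mathcal C$, the map*
$$\mathrm{Hom}^\bullet_K(\mathcal G,\mathcal G')\to\mathrm{Hom}_A^\bullet(\mathbb H\mathcal G,\mathbb H\mathcal G')$$
*is bijective.*

In the two lemmas, $Y$ is a smooth connected projective $T$-variety with no odd cohomology, $\pi:Y\to X$ is a $T$-equivariant morphism, and $\mathcal G=\pi_*\mathbb C_Y$. We fix an adapted $y$, and "orbit" means $P_y$-orbit. No constructibility of $\mathcal G$ along the orbits is assumed. We write $i_Z$ for the inclusion of a locally closed subset $Z\subset X$.

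**Lemma 1.** *For each orbit $O$, the $Q$-module $H_T^\bullet(O,i_O^!\mathcal G)$ is free and concentrated in even degrees.*

*Proof.* Choose a cocharacter $\lambda$ of $T$ which defines $P_y$ and is generic enough that $Y^\lambda=Y^T$. The orbits are the attracting sets of the components of $X^T$. Hence $\pi^{-1}(O)$ is a union of attracting sets of components of $Y^T$.

These attracting sets are affine bundles over the components. Since $Y$ is projective, they can be ordered so that the successive unions are closed [Bi]. By the localization theorem, $Y^T$ has no odd cohomology.

By base change, $H_T^\bullet(O,i_O^!\mathcal G)$ is the equivariant cohomology of $Y$ with supports in $\pi^{-1}(O)$. Each attracting set contributes an even shift of $Q\otimes H^\bullet(Y')$, where $Y'$ is the corresponding component of $Y^T$. All connecting maps vanish by parity, and the lemma follows. ∎

**Lemma 2.** *Let $\mathcal F=IC_{y,w}$. The functor $H_T^\bullet=H_T^\bullet(X,-)$ induces bijections*
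$$\mathrm{Hom}^\bullet_T(\mathcal F,\mathcal G)\to\mathrm{Hom}^\bullet_{A_T}(H_T^\bullet\mathcal F,H_T^\bullet\mathcal G),\qquad \mathrm{Hom}^\bullet_T(\mathcal G,\mathcal F)\to\mathrm{Hom}^\bullet_{A_T}(H_T^\bullet\mathcal G,H_T^\bullet\mathcal F).$$

*Proof.* Shift $\mathcal F$ so that its stalks lie in even degrees. For a locally closed union of orbits $Z$, put
$$\mathsf F(Z)=H_T^\bullet(Z,i_Z^*\mathcal F),\qquad \mathsf G(Z)=H_T^\bullet(Z,i_Z^!\mathcal G),\qquad \mathsf H(Z)=\mathrm{Hom}_T^\bullet(i_Z^*\mathcal F,i_Z^!\mathcal G).$$
Taking cohomology gives a map $h_Z:\mathsf H(Z)\to\mathrm{Hom}^\bullet_{A_T}(\mathsf F(Z),\mathsf G(Z))$. We first make three observations about an orbit $O$. It contains a point $vB$ with $v\in W$.

(i) The orbit $O$ is an affine bundle over $O^T$, which is a flag variety of $\mathfrak m$. So $H_T^\bullet(O)$ is even and is a quotient of $A_T$. It is supported on the graph
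$$\Lambda_O=\{(t,v^{-1}t)\mid t\in\mathfrak t\}\subset\mathfrak t\times\mathfrak h.$$
Distinct orbits have distinct graphs, because the pointwise stabilizer of $\mathfrak t$ in $W$ is the Weyl group of $\mathfrak m$. The intersection of two distinct graphs projects to a proper subspace of $\mathfrak t$. Consequently, there is no nonzero $A_T$-map from a module supported on some of the graphs to a $Q$-torsion-free module supported on the others.

(ii) The cohomology sheaves of $i_O^*\mathcal F$ are constant and lie in even degrees. As $H_T^\bullet(O)$ is even, $i_O^*\mathcal F$ is a direct sum of even shifts of $\mathbb C_O$. Thus $\mathsf H(O)$ is even by Lemma 1, and so is the compactly supported cohomology $H^\bullet_{T,c}(O,\mathcal F)$. Moreover $h_O$ is bijective, since $A_T\to H_T^\bullet(O)$ is surjective.

(iii) The restriction $\mathsf F(X)\to\mathsf F(O)$ is surjective. Indeed, by (ii) the quotient of $\mathsf F(O)$ by the augmentation ideal of $A_T$ is the stalk of $\mathcal F$ at $vB$. The module $\mathsf F(X)$ maps onto $H^\bullet(X,\mathcal F)$ by parity, and hence onto this stalk by (F3). Now apply the graded Nakayama lemma.

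We prove that $h_Z$ is bijective for closed $Z$, by induction on the number of orbits. Let $O$ be an orbit which is open in $Z$, and put $Z'=Z\setminus O$. By parity we have exact sequences
$$0\to H^\bullet_{T,c}(O,\mathcal F)\to\mathsf F(Z)\to\mathsf F(Z')\to0,$$
$$0\to\mathsf G(Z')\to\mathsf G(Z)\to\mathsf G(O)\to0,$$
$$0\to\mathsf H(Z')\to\mathsf H(Z)\to\mathsf H(O)\to0.$$
In particular, $\mathsf G(Z')$ is free over $Q$ and is supported on the graphs of the orbits in $Z'$. The restriction $\mathsf F(Z)\to\mathsf F(O)$ is surjective by (iii). Its kernel is a quotient of the cohomology of $i_Z^*\mathcal F$ with supports in $Z'$, so it too is supported on the graphs of the orbits in $Z'$.

Let $\varphi:\mathsf F(Z)\to\mathsf G(Z)$ be an $A_T$-map. By (i), it induces a map $\mathsf F(O)\to\mathsf G(O)$. By (ii) and the third sequence, there is an $f\in\mathsf H(Z)$ inducing the same map. Then $\varphi-h_Z(f)$ takes values in $\mathsf G(Z')$, and by (i) it annihilates $H^\bullet_{T,c}(O,\mathcal F)$. So it comes from a map $\mathsf F(Z')\to\mathsf G(Z')$, which lies in the image of $h_{Z'}$ by induction. Thus $h_Z$ is surjective.

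Suppose $h_Z(f)=0$. Then $h_O(f|_O)=0$ by (iii), so $f$ comes from some $f'\in\mathsf H(Z')$. The first two sequences give $h_{Z'}(f')=0$, whence $f'=0$.

Taking $Z=X$ gives the first bijection. Both $\mathcal F$ and $\mathcal G$ are Verdier self-dual up to shift, and their cohomology is free over $Q$. Since $X$ is compact, Verdier duality induces $\mathrm{Hom}_Q(-,Q)$ on their cohomology. The second bijection therefore follows from the first. ∎

*Proof of Proposition 1.* By additivity we may assume that $\mathcal G'=\mathrm{Av}\,\mathcal F[-s]$ with $\mathcal F=IC_{y,w}$.

For any parameter $(y',w')$, let $Y'$ be the $y'$-translate of a Bott–Samelson resolution of the Schubert variety of $w_{y'}w'$. Then $\mathrm{Av}\,IC_{y',w'}$ is a summand of a shift of the direct image of the constant sheaf on $K\times_{K\cap P_{y'}}Y'$. This variety is smooth, connected and projective, and has no odd cohomology. Hence the second bijection of Lemma 2 holds for every $\mathcal G\in\mathcal C$, viewed as a $T$-equivariant complex.

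Adjunction and the contractibility of $B_K/T$ give
$$\mathrm{Hom}^\bullet_K(\mathcal G,\mathcal G')=\mathrm{Hom}^\bullet_T(\mathcal G,\mathcal F),\qquad \mathbb H\mathcal G'=H_T^\bullet\mathcal F.$$
Since $K$ is connected, $H_T^\bullet\mathcal G=A_T\otimes_A\mathbb H\mathcal G$. Therefore
$$\mathrm{Hom}^\bullet_A(\mathbb H\mathcal G,\mathbb H\mathcal G')=\mathrm{Hom}^\bullet_{A_T}(H_T^\bullet\mathcal G,H_T^\bullet\mathcal F).$$
If $f:\mathcal G\to\mathcal G'$ is adjoint to $f^\flat:\mathcal G\to\mathcal F$, then $\mathbb H(f)$ is the composition of $\mathbb H\mathcal G\to H_T^\bullet\mathcal G$ with $H_T^\bullet(f^\flat)$. So the map in the proposition is the second bijection of Lemma 2. ∎

*Proof of Theorem 1.* The quotient $\nabla_{y,w}/IC_{y,w}$ has composition factors $IC_{y,w'}$ supported on smaller orbits. By induction and the long exact sequences, the modules $F^i_{y,w}$ have collectively the same simple subquotients as the modules $R^i\Gamma(L_{y,w})$. By (F2), these are the modules $M=M(\mathcal M)$, where $\mathcal M$ runs over the simple perverse sheaves in $\mathcal C$.

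Put $S(M)=\mathbb H\mathcal M$. By Proposition 1, the degree zero endomorphism ring of $S(M)$ is $\mathbb C$, so $S(M)$ is nonzero and indecomposable. For the same reason, $S(M)\simeq S(M')(a)$ forces $M\simeq M'$ and $a=0$.

By (1), $S(M)$ is free over $Q^{W_{\mathfrak k}}$. Hence $S(M)/Q_+^{W_{\mathfrak k}}S(M)=H^\bullet(X,\mathcal M)$, and $S(M)$ is centered by the hard Lefschetz theorem [BBD].

Now apply $\mathbb H$ to the decomposition
$$\mathrm{Av}\,IC_{y,w}\simeq\bigoplus_i{}^pH^i(\mathrm{Av}\,IC_{y,w})[-i],$$
in which the perverse cohomology sheaves are semisimple. Together with (1), (F2) and the Krull–Schmidt property, this proves a) and b).

By (F1), $\mathrm{Ext}^1(M,M')$ is the group of extensions of $K$-equivariant perverse sheaves, which equals $\mathrm{Hom}_K(\mathcal M,\mathcal M'[1])$. So c) follows from Proposition 1.

For d) we use the translation principle [Ka], [KV], [Mi]. Translation from $\theta$ to $\theta'$ is exact and commutes with $R^i\Gamma$. It takes each dual generalized Verma module to such a module or to zero, and every one with central character $\theta'$ arises in this way. It annihilates $M$ exactly when $\mathcal M$ is a shifted pull-back along $\pi_\sigma:X\to G/P_\sigma$ for some $\sigma\in\Sigma$, where $P_\sigma=B\cup B\sigma B$. The other simple modules go to pairwise non-isomorphic simple modules.

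The sheaf $\mathcal M$ is such a pull-back if and only if
$$\pi_\sigma^*\pi_{\sigma*}\mathcal M[1]\simeq\mathcal M[1]\oplus\mathcal M[-1].$$
The functor $\pi_\sigma^*\pi_{\sigma*}[1]$ commutes with $\mathrm{Av}$ and preserves $\mathcal C$. By the projective bundle formula, $\mathbb H$ turns it into $-\otimes_RS_\sigma$. Proposition 1 now gives d). ∎

*Proof of Theorem 2.* Put $P=y^{-1}P_yy$ and
$$Y'=P\times_BP_{\sigma_1}\times_B\cdots\times_BP_{\sigma_r}/B.$$
Map $Y'$ to $X$ by $[p,p_1,\dots,p_r]\mapsto ypp_1\cdots p_rB$. This map is $P_y$-equivariant. The conditions $p_j\in B$ define the components of a simple normal crossing divisor. Since $w$ has minimal length in $W_yw$, the complement of this divisor maps isomorphically onto the orbit $P_y\,ywB/B$.

Let $Y=K\times_{B_K}Y'$, let $n=\dim Y$, and let $\pi:Y\to X$ be the induced projective map. Let $u:Y^\circ\to Y$ be the inclusion of the complement of the induced divisor. For $I\subset\{1,\dots,r\}$, let $Y_I$ be the intersection of the components indexed by $I$. Then
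$$\mathrm{Av}\,\nabla_{y,w}=\pi_*u_*\mathbb C_{Y^\circ}[n].$$

Consider the complex $\mathcal K^\bullet$ with terms
$$\mathcal K^{-j}=\bigoplus_{|I|=j}\pi_*\mathbb C_{Y_I}[n-2j],$$
whose differential is the alternating sum of the Gysin maps. By the decomposition theorem on $Y'$, these terms lie in $\mathcal C$. The projective bundle formula gives
$$\mathbb H(\pi_*\mathbb C_{Y_I}[n-2j])=S_{y,e}\otimes_R\Big(\bigotimes_{l\notin I}S_{\sigma_l}\Big)(-j).$$
The Gysin map in position $l$ is induced by a nonzero map $R(-1)\to S_{\sigma_l}$. Thus $\mathbb H\mathcal K^\bullet\simeq C_{y,w}$.

The weight filtration of $u_*\mathbb C_{Y^\circ}[n]$ has successive quotients $\bigoplus_{|I|=j}\mathbb C_{Y_I}[n-j]$, and consecutive quotients are connected by the Gysin maps. It yields a spectral sequence
$$E_1^{c,q}={}^pH^q(\mathcal K^c)\ \Longrightarrow\ {}^pH^{c+q}(\mathrm{Av}\,\nabla_{y,w}),$$
in which $d_1$ is induced by the differential of $\mathcal K^\bullet$. Since $\pi$ is projective, it degenerates at $E_2$ [Sa, Proposition 2.15].

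By Proposition 1, $\mathcal K^\bullet$ is the direct sum of a contractible complex and a complex $\mathcal K_{\min}^\bullet$ with $\mathbb H\mathcal K^\bullet_{\min}\simeq C^{\min}_{y,w}$. The functor ${}^pH^q$ retains only the components $\mathcal M[-q]\to\mathcal M'[-q]$ of the differential, and each of these is zero or an isomorphism. By minimality they all vanish in $\mathcal K^\bullet_{\min}$.

Hence $E_2^{c,q}={}^pH^q(\mathcal K^c_{\min})$. This perverse sheaf is semisimple, and it contains $\mathcal M$ as many times as $S(M)(-q)$ occurs in degree $c$ of $C^{\min}_{y,w}$. Put $q=i-c$ and apply (F2). ∎

We turn to Theorem 3. Clearly a) implies b). Also d) implies c): for each pair on the list, $\mathfrak k^\perp$ is zero, trivial, adjoint, or the simple module whose highest weight is the highest short root. The two remaining implications are the next two propositions.

**Proposition 2.** *Condition b) of Theorem 3 implies condition d).*

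*Proof.* Let $\Xi$ be the semigroup of highest weights of the simple $G$-modules having a nonzero $K$-fixed vector. The dimension $r$ of its span is the rank of $G/K$. Let $c$ be the complexity of $G/K$, and let $K_*$ be the generic stabilizer of $K$ in $\mathfrak k^\perp$. Panyushev's formulas [Pan] state that
$$r=\mathrm{rk}\,G-\mathrm{rk}\,K_*,\qquad 2c+r=\dim\mathfrak k^\perp-\dim K/K_*.\tag{2}$$

A simple $G$-module with highest weight $\xi\in\Xi$ has $V(0)$ as its unique minimal $\mathfrak k$-type. If it is basic, it is therefore a subquotient of some $F^s(\mathfrak p,E)$ with $\mathfrak t$ acting on $E$ by $-2\rho_{\mathfrak n}^\perp$. The central character of $F^s(\mathfrak p,E)$ is that of $N_{\mathfrak p}(E)$. It is represented by a weight whose restriction to $\mathfrak t$ depends only on $\mathfrak p$ and on the $\mathfrak t$-weight of $E$.

There are finitely many $\mathfrak p$ and finitely many elements of $W$. So b) forces $\Xi$ to lie in a finite union of affine subspaces of $\mathfrak h^*$ of dimension $\mathrm{rk}\,G-\mathrm{rk}\,K$. As $\Xi$ is Zariski dense in its span, $r\le\mathrm{rk}\,G-\mathrm{rk}\,K$. By (2), $K_*$ contains a maximal torus of $K$.

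Put $\mathfrak z=\mathfrak m\cap\mathfrak k^\perp$, so that $\mathfrak m=\mathfrak t\oplus\mathfrak z$. We have shown that $K\cdot\mathfrak z$ is dense in $\mathfrak k^\perp$. Hence $[\mathfrak k,z]+\mathfrak z=\mathfrak k^\perp$ for generic $z\in\mathfrak z$. Since $\mathrm{ad}\,z$ preserves $\mathfrak t$-weights,
$$[\mathfrak k^\beta,z]=(\mathfrak k^\perp)^\beta\qquad\text{for all }\beta\ne0.\tag{3}$$
This gives condition c). In particular, the center of $\mathfrak k$ acts trivially on $\mathfrak g$, so $\mathfrak k$ is semisimple.

We claim that $[\mathfrak m,\mathfrak m]$ acts trivially on $\mathfrak g^\beta$ for every $\beta\ne0$. Otherwise $\mathfrak g^\beta$ is two dimensional, with a basis $e\in\mathfrak k$, $v\in\mathfrak k^\perp$, and $\mathfrak m$ maps onto $\mathfrak{gl}(\mathfrak g^\beta)$. Let $f$ span $\mathfrak k^{-\beta}$. Suppose that $z\in\mathfrak z$ preserves the line $\mathbb Ce$. Then $[z,e]\in\mathfrak k\cap\mathfrak k^\perp=0$. As $z$ has weight zero, $\mathfrak{sl}(2)$-theory gives $[z,f]=0$. Thus
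$$\langle[z,v],f\rangle=-\langle v,[z,f]\rangle=0,$$
that is, $[z,v]\in\mathbb Cv$. So every element of $\mathfrak m$ which preserves $\mathbb Ce$ also preserves $\mathbb Cv$. This contradicts surjectivity and proves the claim.

Consequently $[\mathfrak m,\mathfrak m]$ is an ideal of $\mathfrak g$, and it is orthogonal to $\mathfrak k$. It accounts for the summands $(\mathfrak s,0)$. After removing it we have $\mathfrak m=\mathfrak h$, and $K_*$ is unchanged. By (2) and (3),
$$2c+r=\dim\mathfrak z=\mathrm{rk}\,G-\mathrm{rk}\,K=r.$$
So $c=0$, and $G/K$ is spherical of minimal rank. By [Re, Proposition 4.2 and Theorem A], such a pair with $\mathfrak g$ and $\mathfrak k$ semisimple is a direct sum of pairs of the last six kinds listed in d). ∎

**Proposition 3.** *Condition c) of Theorem 3 implies condition a).*

*Proof.* Let $\Phi$ be the root system of $\mathfrak k$, and let $\Psi\subset\Phi$ be the $W_{\mathfrak k}$-stable set of nonzero weights of $\mathfrak k^\perp$. As above, $\mathfrak k$ is semisimple. Let $M$ be a simple module of finite type with a minimal $\mathfrak k$-type $V(\mu)$. Then $\mathfrak p=\mathfrak p_{\mu+2\rho}$ is minimal, and $\mathfrak n\cap\mathfrak k^\perp$ has the weights $\Psi^+$, each with multiplicity one.

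We first compute $H_\bullet(\mathfrak n,M)^{\mu+2\rho}$. For $I\subset\Psi^+$, let $\beta_I$ be the sum of the elements of $I$. Filter the standard complex by the number of factors from $\mathfrak n\cap\mathfrak k^\perp$, and refine this filtration by weights. Its subquotients are copies of the standard complex for $H_\bullet(\mathfrak n_{\mathfrak k},M)$, one for each $I$, shifted by $|I|$ in degree and by $\beta_I$ in weight. The copy with $I=\emptyset$ is a subcomplex.

By Kostant's theorem, the contributions in weight $\mu+2\rho$ come from triples $(\delta,w,I)$, where $V(\delta)$ is a $\mathfrak k$-type of $M$, $w\in W_{\mathfrak k}$, and
$$w(\delta+\rho)+\beta_I=\mu+\rho.\tag{4}$$
Such a triple contributes in degree $s-\ell(w)+|I|$.

Write $\rho=\rho'+\rho''$, where $\rho'$ and $\rho''$ are the half-sums of $\Psi^+$ and of $\Phi^+\setminus\Psi^+$. Put $\lambda=\mu+\rho''$. For a simple root $\alpha$, the number $\langle\rho'',\alpha^\vee\rangle$ is $0$ if $\alpha\in\Psi$ and $1$ otherwise. So $\lambda$ is dominant, and the simple roots orthogonal to $\lambda$ lie in $\Psi$.

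The weight $\rho'-\beta_I$ is the half-sum of the set $(\Psi^+\setminus I)\cup(-I)$. The element $w^{-1}$ takes this set to $(\Psi^+\setminus I')\cup(-I')$ for some $I'\subset\Psi^+$. Therefore (4) becomes
$$\mu-\delta=(\lambda-w^{-1}\lambda)+\beta_{I'}.$$
Both terms on the right are nonnegative combinations of positive roots. If either is nonzero, then
$$\|\mu+2\rho\|^2-\|\delta+2\rho\|^2=\langle\mu-\delta,\ \mu+\delta+4\rho\rangle>0,$$
contrary to the minimality of $V(\mu)$.

Hence $\delta=\mu$, $w\lambda=\lambda$ and $I'=\emptyset$. The last condition says that $I=\{\beta\in\Psi^+\mid w^{-1}\beta<0\}$. Since $w$ fixes $\lambda$, it is a product of reflections in simple roots belonging to $\Psi$. So all inversions of $w^{-1}$ lie in $\Psi$, and $|I|=\ell(w)$.

Thus every contribution lies in degree $s$. It follows that $H_j(\mathfrak n,M)^{\mu+2\rho}=0$ for $j\ne s$, and that $E'=H_s(\mathfrak n,M)^{\mu+2\rho}$ is a finite dimensional $\mathfrak m$-module. It also follows that the natural map
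$$H_s(\mathfrak n_{\mathfrak k},M)^{\mu+2\rho}\to E'\tag{5}$$
is injective. Its source is nonzero, because $V(\mu)$ occurs in $M$.

Let $N$ be the span of the $\mathfrak t$-weight vectors in $\mathrm{Hom}_{U(\mathfrak p)}(U(\mathfrak g),E')$, with $\mathfrak n$ acting trivially on $E'$. Shapiro's lemma and the Hochschild–Serre spectral sequence give
$$\mathrm{Ext}^s_{\mathfrak g,\mathfrak t}(M,N)=\mathrm{Ext}^s_{\mathfrak p,\mathfrak t}(M,E')=\mathrm{Hom}_{\mathfrak m}(E',E').$$
Let $\kappa$ be the class corresponding to the identity. Its image under the composition
$$\mathrm{Ext}^s_{\mathfrak g,\mathfrak t}(M,N)\to\mathrm{Ext}^s_{\mathfrak k,\mathfrak t}(M,N)\to\mathrm{Ext}^s_{\mathfrak b_{\mathfrak k},\mathfrak t}(M,E')=\mathrm{Hom}_{\mathfrak t}(H_s(\mathfrak n_{\mathfrak k},M),E')$$
is the nonzero map (5). So $\kappa$ has nonzero image in
$$\mathrm{Ext}^s_{\mathfrak k,\mathfrak t}(M,N)=\mathrm{Hom}_{\mathfrak k}(M,R^s\Gamma N).$$

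This image is a map of $\mathfrak g$-modules. Indeed, $\kappa$ is represented by a $\mathfrak g$-map from $M$ to an injective resolution of $N$. That map takes values in the $\mathfrak k$-finite vectors, and the resolution remains injective over $(\mathfrak k,\mathfrak t)$. Hence $M$ embeds in $R^s\Gamma N$.

The composition factors of $E'$ have the form $E\otimes\Lambda^{\dim\mathfrak n}\mathfrak n$, where $\mathfrak t$ acts on $E$ by $\mu-2\rho_{\mathfrak n}^\perp$. By the long exact sequences, $M$ is a subquotient of one of the corresponding modules $F^s(\mathfrak p,E)$. It contains $V(\mu)$, so it is basic. ∎

## 3. Discussion

Theorems 1 and 2 reduce the classification and the multiplicities to a finite computation. Each $S_{y,w}$ is free of finite rank over $Q^{W_{\mathfrak k}}$, with an explicit action of $R$. Its summands are given by the idempotents in its finite dimensional algebra of degree zero endomorphisms, and $C^{\min}_{y,w}$ is obtained by Gaussian elimination. For symmetric pairs of equal rank, computations of this kind are carried out in [DRZ].

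As an example, take $\mathfrak g=\mathfrak{sl}(2)^{\oplus n}$ with $n\geq2$, and let $\mathfrak k$ be the diagonal $\mathfrak{sl}(2)$. For $n\ge4$ the group $K$ has infinitely many orbits on $X$. Here $A=\mathbb C[t^2,x_1,\dots,x_n]$. It suffices to take $y=e$, and the elements $w$ correspond to subsets $I\subset\{1,\dots,n\}$. Up to shift,
$$S_{e,I}=\mathbb C[t,x_1,\dots,x_n]\big/\big(x_i^2-t^2\ (i\in I),\ \ x_j-t\ (j\notin I)\big).$$
For $|I|\le n-2$ these modules are cyclic over $A$ and have distinct supports. For $|I|=n-1$ they are all isomorphic to $S(M_0)$, where $M_0$ is the finite dimensional simple module. For $|I|=n$ we get $S(M_0)(1)\oplus S(M_0)(-1)$.

So the fundamental series has exactly $2^n-n$ simple subquotients with central character $\theta$. When $|I|=n$, passing to the minimal complex cancels one pair of summands $S(M_0)(-1)$. Theorem 2 then shows that $F^0_{e,I}=M_0$, and that $F^1_{e,I}$ contains $M_0$ with multiplicity $n-1$ and each of the other simple modules once.

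These results do not complete the classification of generalized Harish-Chandra modules. Theorems 1 and 2 assume an integral central character, since the functor $\mathbb H$ is not available for twisted sheaves. They also say nothing about simple modules outside the fundamental series, such as cuspidal weight modules. Finally, they determine multiplicities but not, in general, the $\mathfrak k$-character of each simple module, because the classes of the fundamental series modules need not span the Grothendieck group generated by their composition factors. It would be interesting to know whether the $\mathfrak k$-character of $M$ can be read off directly from $S(M)$.
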